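\documentclass[a4paper,10pt]{article}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ass}{Assumption}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\renewcommand{\labelenumi}{\roman{enumi})}

\newcommand\eps\varepsilon
\newcommand\abs[1]{\lvert#1\rvert}
\newcommand\norm[1]{\lVert#1\rVert}
\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\N{\mathbf{N}}
\newcommand\B{\mathbf{B}}
\newcommand\dx{\mathrm{d}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\tv{d_{\mathrm{TV}}}
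\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\graph}{graph}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\SL}{SL}

\title{Exponential Mixing Implies Bernoulli\\ without Compactness or Invertibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
An exponentially mixing smooth or SRB measure of a $C^{1+\alpha}$ diffeomorphism of a compact manifold is known to be Bernoulli, even if some Lyapunov exponents vanish. We prove that neither compactness nor invertibility is needed. The implication holds for maps of an arbitrary manifold, which may have critical points and discontinuities, provided that the logarithm of the local $C^{1+\alpha}$ norm is integrable. In particular every exponentially mixing absolutely continuous measure of a $C^{1+\alpha}$ map of a closed manifold is Bernoulli, which answers a question of Dolgopyat, Kanigowski and Rodriguez Hertz for such measures. As an application we obtain the Bernoulli property on the non-compact suspensions of smooth ergodic actions of $\SL(n,\Z)$, $n \geq 3$.
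\end{abstract}

\section{Introduction}

There are two common ways to say that a deterministic system behaves like a random one. The first is the Bernoulli property: after a measurable change of coordinates the system is a sequence of independent trials. The second is exponential mixing: the correlation between two smooth observations decays exponentially in the time that separates them. The first notion concerns arbitrarily long strings of observations and ignores the smooth structure. The second one depends on the smooth structure and involves only two instants of time. It is therefore not obvious that they are related.

The geometric method for proving the Bernoulli property goes back to Ornstein and Weiss \cite{OW73}. It was carried over to smooth and SRB measures with non-zero Lyapunov exponents (see \cite{Pesin77}, \cite{Ledrappier84}), to maps of the interval (see \cite{Ledrappier81}) and to hyperbolic systems with singularities (see \cite{KS86}, \cite{CH96}). If some exponents vanish, then even the Kolmogorov property does not imply the Bernoulli property (see \cite{Katok80}). Dolgopyat, Kanigowski and Rodriguez Hertz proved in \cite{DKRH} that exponential mixing does imply it, for $C^{1+\alpha}$ diffeomorphisms of a compact manifold which preserve a smooth measure. Maldonado \cite{Maldonado} extended this theorem to SRB measures of such diffeomorphisms. There are further results for homogeneous systems (see \cite{Kanigowski}) and for some classes of skew products (see \cite{DQ}, \cite{Doucette}). In \cite[Question 1.4]{DKRH} it is asked whether an exponentially mixing non-atomic measure of a $C^{1+\alpha}$ \emph{map} has positive entropy, is Kolmogorov, or is Bernoulli.

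In this article we will prove that exponential mixing implies the Bernoulli property for absolutely continuous and SRB measures of maps on arbitrary manifolds (see Theorem \ref{thm:main}). The manifold need not be compact or complete, and the map may be non-invertible, unbounded and discontinuous. Uniform bounds are replaced by one logarithmic integrability assumption. For a $C^{1+\alpha}$ map of a closed manifold this assumption always holds. So for absolutely continuous measures the question above has a positive answer, whatever the critical set looks like. Our other main example is the action of a diagonal matrix on the suspension of a smooth action of $\SL(n,\Z)$. Here the space is never compact and zero exponents are always present (see Section \ref{sec:applications}).

We start by recalling Ornstein's criterion for the Bernoulli property (see Section \ref{sec:prelim}). Then we introduce the assumptions and state the results (see Section \ref{sec:setting}). The only tools from Pesin theory that we need are Lyapunov charts and the graph transform (see Section \ref{sec:charts}).

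The core of the proof is an approximate Markov property. We cut most of the space into exponentially small boxes which are elongated in the centre-stable direction (see Section \ref{sec:boxes}). In Section \ref{sec:ac} we show that a typical future itinerary gets almost the same mass from all graphs that cross a box. In Section \ref{sec:conditional} we show that the measure conditioned on the past is essentially an average of measures on such graphs. Hence past and future are almost independent once the present box is known. In Section \ref{sec:proof} this is used at two different times, and exponential mixing makes the two boxes almost independent.

Two ideas of this scheme are due to \cite{DKRH}: exponential mixing gives access to exponentially small scales, where subexponential growth in the centre direction does no harm, and a finite time holonomy between exponentially close transversals almost preserves measure. Pushing forward transversal discs is also classical (see \cite{PS82}). In \cite{DKRH} the holonomy comes from a fake centre-stable foliation, and the argument uses the H\"older continuity of the Oseledets splitting, with an exponent that depends on a global bound for the derivative. We compare the graphs one cylinder set at a time instead. Each comparison takes place in the charts along a single orbit, so that no foliation and no continuity of the splitting are required. This is what allows us to give up compactness and invertibility. We do not decide whether the integrability assumption can be dropped, and we do not treat measures without any absolute continuity.

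\section{Preliminaries} \label{sec:prelim}

We collect the notation and the facts from Ornstein theory that will be needed. Let $f$ be a measure-preserving map of a standard Borel probability space $(M,\mu)$.

\subsection{Partitions and Total Variation}

If $\cP$ is a countable partition of $M$, then $\cP(x)$ is the element containing $x$, and $\cP^n := \bigvee_{j=0}^{n-1} f^{-j}\cP$. The total variation distance of two probability measures on a countable set is
\begin{align*}
\tv(\nu,\nu') := \sum_c \big(\nu(c) - \nu'(c)\big)^+ = \frac12 \sum_c \abs{\nu(c) - \nu'(c)}.
\end{align*}
It does not increase if the same map or the same Markov kernel is applied to both measures. For random variables $Y,Z$ and a Markov kernel $\mathbf{q}$ we write $\Law(Y,Z) \otimes \mathbf{q}$ for the law of $(Y,Z,Z')$, where, given $(Y,Z)$, the variable $Z'$ has the distribution $\mathbf{q}(Z,\cdot)$.

\subsection{The Bernoulli Property}

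The \emph{natural extension} of $(f,\mu)$ is the left shift $\hat f$ on the space $\hat M$ of all sequences $z = (x_j)_{j \in \Z}$ with $x_{j+1} = f(x_j)$, together with the unique invariant probability measure $\hat\mu$ under which $x_0$ has law $\mu$. The coordinates of $z$ will always be called $x_j$. We say that $(f,\mu)$ is \emph{Bernoulli} if $(\hat f,\hat\mu)$ is isomorphic to the shift of a sequence of independent and identically distributed random variables. The entropy may be infinite, and the one-point system is allowed.

For a finite partition $\cP$ of $M$ we consider the random words $\Pi_i^j := (\cP(x_i),\dots,\cP(x_j))$ on $(\hat M,\hat\mu)$. For two laws on words of length $n$ let $\bar d_n$ be the minimum, over all couplings, of the expected proportion of places at which the two words differ.

\begin{definition}
The partition $\cP$ is called very weak Bernoulli if for every $\eps > 0$ there is an $n$ such that for all $m \geq 1$
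\begin{align*}
\int \bar d_n\Big( \Law\big(\Pi_0^{n-1} \,\big|\, \Pi_{-m}^{-1}\big), \Law\big(\Pi_0^{n-1}\big) \Big) \,\dx\hat\mu \leq \eps.
\end{align*}
\end{definition}

\begin{theorem} \label{thm:ornstein}
Let $(f,\mu)$ be ergodic. If there is an increasing sequence of finite very weak Bernoulli partitions which separates the points of $M$, then $(f,\mu)$ is Bernoulli.
\end{theorem}

\begin{proof}
A very weak Bernoulli partition generates a Bernoulli factor of the natural extension, and an increasing union of Bernoulli factors is Bernoulli. See \cite{Ornstein70}, \cite{Ornstein74} and \cite{OW73}.
\end{proof}

\section{Exponentially Mixing Maps} \label{sec:setting}

In this section we will describe the class of systems, check that absolutely continuous measures belong to it, and state the results.

\subsection{Assumptions}

Let $M$ be a second countable Riemannian manifold of dimension $d$ without boundary. Let $f : M \to M$ be a Borel map and $\mu$ an invariant Borel probability measure. We fix countably many smooth charts $\kappa_i : M_i \to \R^d$ with $\abs{D\kappa_i^{-1}} \leq 1$ and a Borel function $x \mapsto i(x)$ with $x \in M_{i(x)}$. Wherever the expressions make sense, put
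\begin{align*}
e_x(v) := \kappa_{i(x)}^{-1}\big(\kappa_{i(x)}(x) + v\big), \qquad f_x := e_{f(x)}^{-1} \circ f \circ e_x .
\end{align*}
Thus $f_x$ represents $f$ near $x$, and $f_x(0) = 0$. For $M = \R^d$ one may take $e_x(v) = x + v$.

\begin{ass} \label{ass:mixing}
For every compact set $K \subset M$ there are $s \in \N$ and $\gamma, C_K > 0$ such that
\begin{align} \label{eq:mixing}
\Big| \int \varphi \cdot \psi\circ f^n \,\dx\mu - \int \varphi \,\dx\mu \int \psi \,\dx\mu \Big| \leq C_K e^{-\gamma n} \norm{\varphi}_{C^s} \norm{\psi}_{C^s}
\end{align}
for all $n \geq 1$ and all smooth functions $\varphi,\psi$ supported in $K$.
\end{ass}

\begin{ass} \label{ass:integrability}
There are $\alpha \in (0,1]$ and a Borel function $R \geq 1$ with $\log R \in \mathcal{L}^1(\mu)$ such that for $\mu$-a.e.\ $x$ the map $f_x$ is defined and differentiable on the ball $B(0,1/R(x))$, and on this ball
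\begin{align*}
\abs{D_0 f_x} \leq R(x), \qquad \abs{D_v f_x - D_{v'} f_x} \leq R(x) \abs{v - v'}^\alpha .
\end{align*}
\end{ass}

Assumption \ref{ass:mixing} implies ergodicity. Indeed, if $f^{-1}A = A$, approximate $\mathbf{1}_A$ in $\mathcal{L}^2(\mu)$ by a smooth function $\varphi$ of compact support and let $n \to \infty$ in \eqref{eq:mixing} with $\psi = \varphi$. This gives $\mu(A) = \mu(A)^2$. Hence, by Assumption \ref{ass:integrability} and the multiplicative ergodic theorem, the cocycle $D_0f_x$ has constant Lyapunov exponents. Let $u$ be the number of positive ones, counted with multiplicity. The \emph{centre-stable space}
\begin{align*}
E^{cs}(x) := \Big\{ v \in \R^d : \limsup_{n\to\infty} \frac1n \log \abs{D_0f_{f^{n-1}x} \cdots D_0f_x \, v} \leq 0 \Big\}
\end{align*}
depends measurably on $x$ and has codimension $u$ almost everywhere. The cases $u = 0$ and $u = d$ are included in all that follows, $\R^0$ being a point of volume one.

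By a \emph{disc} we mean an embedded $C^1$ submanifold $D \subset M$ diffeomorphic to $\R^u$. It is \emph{transversal at} $x \in D$ if the tangent space of $e_x^{-1}(D)$ at $0$ is a complement of $E^{cs}(x)$.

\begin{ass} \label{ass:discs}
We have $\log\abs{\det D_0f_x} \in \mathcal{L}^1(\mu)$, and $\mu$ is an average $\int \sigma_\omega \,\dx\pi(\omega)$ of a measurable family of probability measures with the following property. Each $\sigma_\omega$ is absolutely continuous with respect to the volume on some disc $D_\omega$, and this disc is transversal at $\sigma_\omega$-almost every point.
\end{ass}

Apart from ergodicity, Assumption \ref{ass:mixing} is needed only in Lemma \ref{lem:mixing}. Assumption \ref{ass:integrability} and the first part of Assumption \ref{ass:discs} provide the charts of Lemma \ref{lem:charts}. The discs enter in Proposition \ref{prop:markov}.

An SRB measure with integrable $\log\abs{\det D_0f_x}$ satisfies Assumption \ref{ass:discs} by its definition: take the conditional measures on local unstable manifolds (see \cite{QXZ09} for the non-invertible case). Absolutely continuous measures need no further hypothesis.

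\begin{lemma} \label{lem:ac}
Let Assumptions \ref{ass:mixing} and \ref{ass:integrability} hold. If $\mu$ is absolutely continuous with respect to the volume of $M$, then Assumption \ref{ass:discs} holds.
\end{lemma}

\begin{proof}
Let $\varrho(x)$ be the value at $x$ of the density of $\mu$ in the chart $\kappa_{i(x)}$. For $\mu$-a.e.\ $x$ both $x$ and $fx$ are Lebesgue points of the respective densities, and $\varrho$ is positive and finite at both. Given $\eps > 0$, for small $t$ the set $f_x(B(0,t))$ lies in the $\eps t$-neighbourhood $B'$ of $D_0f_x(B(0,t))$. By invariance $\mu(e_x B(0,t)) \leq \mu(e_{fx}B')$. Dividing by the volume of $B(0,t)$ and letting first $t$ and then $\eps$ tend to zero we get
\begin{align*}
\varrho(x) \leq \varrho(fx)\, \abs{\det D_0f_x}.
\end{align*}
So the $n$-th Birkhoff average of $\log\abs{\det D_0f_x}$ is at least $\frac1n(\log\varrho - \log\varrho\circ f^n)$, which tends to zero in measure. The positive part of $\log\abs{\det D_0f_x}$ is integrable. By the ergodic theorem the integral of this function is non-negative, and hence the function is integrable.

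By Fubini's theorem on the Grassmannian there is a $u$-dimensional subspace $E \subset \R^d$ which is a complement of $E^{cs}(x)$ for $\mu$-a.e.\ $x$. Divide $M$ into countably many Borel sets such that on each of them $i(x)$ has a constant value $i$ and the image under $\kappa_i$ lies in an open ball contained in $\kappa_i(M_i)$. On each of these sets decompose $\mu$ along the intersections of the ball with the translates of $E$. By Fubini's theorem this gives the measures $\sigma_\omega$.
\end{proof}

\subsection{Regular Partitions}

\begin{definition}
A finite Borel partition $\cP$ of $M$ is called regular if there is a Borel function $R_\cP \geq R$ with $\log R_\cP \in \mathcal{L}^1(\mu)$ such that $e_x(B(0,1/R_\cP(x))) \subset \cP(x)$ for $\mu$-a.e.\ $x$.
\end{definition}

\begin{lemma} \label{lem:regular}
There is an increasing sequence of regular partitions which separates the points of $M$.
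\end{lemma}

\begin{proof}
Choose countably many $1$-Lipschitz functions $h : M \to [0,1]$ which separate points. For each of them Fubini's theorem shows that $\log\abs{h - t} \in \mathcal{L}^1(\mu)$ for almost every $t \in [0,1]$. Since $e_x$ is $1$-Lipschitz on $B(0,1/R(x))$, the partition into $\{h < t\}$ and $\{h \geq t\}$ is then regular. Let $t$ run through a countable dense set of such values and take finite joins.
\end{proof}

\subsection{The Main Theorem}

We can now state our main result.

\begin{theorem} \label{thm:main}
Let $(f,\mu)$ satisfy Assumptions \ref{ass:mixing} and \ref{ass:integrability}. Suppose that $\mu$ is absolutely continuous or, more generally, that Assumption \ref{ass:discs} holds. Then $(f,\mu)$ is Bernoulli. In particular, unless $\mu$ is a point mass, the entropy is positive and the natural extension is a Kolmogorov automorphism.
\end{theorem}

It will follow from a stronger statement. A long future word is almost independent of the whole past in total variation, after a gap which is an arbitrarily small fraction of its length.

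\begin{theorem} \label{thm:tv}
Under the assumptions of Theorem \ref{thm:main}, for every regular partition $\cP$ and every integer $N \geq 1$
\begin{align*}
\lim_{k\to\infty}\ \sup_{m \geq 1}\ \tv\Big( \Law\big(\Pi_{-m}^{-1}, \Pi_k^{k+Nk-1}\big),\ \Law\big(\Pi_{-m}^{-1}\big) \times \Law\big(\Pi_k^{k+Nk-1}\big) \Big) = 0 .
\end{align*}
\end{theorem}

Both theorems are proved in Section \ref{sec:proof}. In view of Lemma \ref{lem:ac} we suppose until the end of that section that Assumptions \ref{ass:mixing}--\ref{ass:discs} hold, and we fix a regular partition $\cP$.

\section{Lyapunov Charts and the Graph Transform} \label{sec:charts}

The material of this section is standard (see \cite{KM95}, \cite{BP07}). We give the proofs because we need a particular normalization. Fix $\lambda > 0$ such that all positive Lyapunov exponents exceed $3\lambda$, and let $0 < \delta \leq \lambda/12$. On $\R^u \times \R^{d-u}$ we use the norm $\norm{(a,b)} := \max\{\abs{a},\abs{b}\}$, and $\B(t)$ is the open ball of radius $t$ around $0$ in this norm.

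\subsection{Lyapunov Charts}

In the next lemma the integrability of a local norm takes the place of a uniform bound. This device is used in \cite{KS86} for maps with singularities and in \cite{Biskamp12} for systems on $\R^d$.

\begin{lemma} \label{lem:charts}
On an invariant set $\hat M_0 \subset \hat M$ of full measure there is a measurable family of linear isomorphisms $L(z) : \R^d \to \R^u \times \R^{d-u}$ such that:
\begin{enumerate}
\item $\abs{v} \leq \norm{L(z)v}$ for all $v$, and $L(z)E^{cs}(x_0) = \{0\} \times \R^{d-u}$;
\item the chart $\Psi_z := e_{x_0} \circ L(z)^{-1}$ is defined on $\B(2)$ and maps it into $\cP(x_0)$;
\item the map $g_z := L(\hat fz) \circ f_{x_0} \circ L(z)^{-1}$ is defined and $C^1$ on $\B(2)$ and has the form
\begin{align*}
g_z(a,b) = (U_z a, S_z b) + h_z(a,b)
\end{align*}
with linear maps satisfying $\abs{U_z^{-1}} \leq e^{-2\lambda}$ and $\abs{S_z} \leq e^{\delta}$, and with $h_z(0) = 0$ and $\norm{D_v h_z} \leq \delta \norm{v}^\alpha$.
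\end{enumerate}
\end{lemma}

\begin{proof}
Call a positive function $c$ on $\hat M$ tempered if $\frac1n \log c(\hat f^n z) \to 0$ almost everywhere as $n \to \pm\infty$. By Birkhoff's theorem $R(x_0)$ and $R_\cP(x_0)$ are tempered. Since $\abs{(D_0f_x)^{-1}} \leq R(x)^{d-1}/\abs{\det D_0f_x}$, the functions $\log^+\abs{(D_0f_x)^{\pm1}}$ are integrable. Thus the Oseledets--Pesin reduction theorem \cite[Theorem S.2.10]{KM95} applies over the invertible map $\hat f$. It gives isomorphisms $L_0(z)$ with tempered norms $\norm{L_0(z)^{\pm1}}$ which send $E^{cs}(x_0)$ to $\{0\}\times\R^{d-u}$ and make $L_0(\hat fz) \, D_0f_{x_0} \, L_0(z)^{-1}$ block diagonal. The inverse of the first block has norm at most $e^{-3\lambda+\delta/2}$ and the second block has norm at most $e^{\delta/2}$.

The function
\begin{align*}
c_0(z) := 2R_\cP(x_0)\norm{L_0(z)^{-1}} + \Big( \delta^{-1}e^{\delta/2} R(x_0) \norm{L_0(\hat fz)} \, \norm{L_0(z)^{-1}}^{1+\alpha} \Big)^{1/\alpha}
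\end{align*}
is tempered. Hence $c(z) := \sup_{n\in\Z} c_0(\hat f^nz)e^{-\delta\abs{n}/2}$ is finite almost everywhere, and $c(\hat fz)/c(z)$ lies in $[e^{-\delta/2},e^{\delta/2}]$. Put $L := cL_0$. Then $\norm{L(z)^{-1}} \leq 1/(2R_\cP(x_0))$, which gives i), ii) and the domain of $g_z$. The blocks change by a factor of at most $e^{\delta/2}$. Finally
\begin{align*}
\norm{D_vh_z} \leq \norm{L(\hat fz)} \, R(x_0) \, \norm{L(z)^{-1}}^{1+\alpha} \norm{v}^\alpha \leq \delta\norm{v}^\alpha
\end{align*}
by the choice of the second term of $c_0$.
\end{proof}

For $0 < t \leq 1$ let $\mathrm{pr}_t$ project each of the two components to the closed Euclidean ball of radius $t$. We define on the whole space
\begin{align*}
g_z^t(a,b) := (U_za,S_zb) + h_z(\mathrm{pr}_t(a,b)).
\end{align*}
This map agrees with $g_z$ on $\B(t)$, and its non-linear part has Lipschitz constant at most $\delta t^\alpha$.

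\subsection{The Graph Transform}

\begin{lemma} \label{lem:graph}
Let $z \in \hat M_0$ and let $\Gamma : \R^u \to \R^{d-u}$ be Lipschitz. Suppose that
\begin{align*}
\theta := \delta t^\alpha \max\{1,\Lip\Gamma\} \leq \delta .
\end{align*}
Let $\Phi(a)$ be the first component of $g_z^t(a,\Gamma(a))$. Then $\Phi$ is a bi-Lipschitz homeomorphism of $\R^u$, so that $g_z^t(\graph\Gamma)$ is the graph of a function $\Gamma'$, and:
\begin{enumerate}
\item $\Lip\Gamma' \leq \max\{1,\Lip\Gamma\}$ and $\Lip\Gamma' \leq e^{-\lambda/2}\Lip\Gamma + \theta$;
\item $\abs{\Gamma'(0)} \leq e^{3\delta}\abs{\Gamma(0)}$;
\item $\abs{a} \leq e^{-\lambda}\big(\abs{\Phi(a)} + \theta\abs{\Gamma(0)}\big)$ for all $a$;
\item $(1-\theta)^u \leq \abs{\det D\Phi}/\abs{\det U_z} \leq (1+\theta)^u$ almost everywhere.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $a \mapsto h_z(\mathrm{pr}_t(a,\Gamma(a)))$ is $\theta$-Lipschitz. So $U_z^{-1}\Phi$ differs from the identity by a contraction with constant at most $\theta e^{-2\lambda}$. This shows that $\Phi$ is a bi-Lipschitz homeomorphism and gives iv); here and below we may suppose $\lambda \leq 1$, so that $\theta < 1$. Moreover
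\begin{align} \label{eq:expansion}
\abs{\Phi(a) - \Phi(a')} \geq (e^{2\lambda} - \theta)\abs{a-a'} \geq e^{\lambda}\abs{a-a'}.
\end{align}
Hence $\Lip\Gamma' \leq e^{-\lambda}(e^\delta\Lip\Gamma + \theta)$, which implies i). The image $(a',b')$ of $(0,\Gamma(0))$ satisfies $\abs{a'} \leq \delta t^\alpha\abs{\Gamma(0)}$ and $\abs{b'} \leq (e^\delta+\theta)\abs{\Gamma(0)}$. Since $a' = \Phi(0)$, we get iii) from \eqref{eq:expansion}. Finally $\abs{\Gamma'(0)} \leq \abs{b'} + \abs{a'}\Lip\Gamma' \leq (e^\delta + 2\theta)\abs{\Gamma(0)}$, which gives ii).
\end{proof}

\section{Construction of the Partition into Boxes} \label{sec:boxes}

Fix $\eta \in (0,1/4)$, a compact set $K$ with $\mu(\interior K) > 1-\eta$, a number $\delta$ and the charts of Lemma \ref{lem:charts}. Choose $\ell \geq 1$ such that the Pesin set $\{z \in \hat M_0 : \norm{L(z)} \leq \ell\}$ has measure greater than $1-\eta$. Put
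\begin{align*}
\beta := \frac{\eta}{2d}, \qquad H := \frac{4\sqrt d\,\ell}{\beta},
\end{align*}
and choose $\tau > 0$ so small that
\begin{align} \label{eq:tau}
4\ell\tau \leq 1, \qquad \tau\sqrt d\,H \leq \frac\beta2, \qquad \Big(\frac{1+2\ell\tau}{1-2\ell\tau}\Big)^u \leq 1 + \frac\eta2 .
\end{align}

\subsection{Adapted Coordinates}

\begin{lemma} \label{lem:patches}
There are finitely many disjoint compact sets $K_\iota \subset \interior K$ of total measure greater than $1-\eta$, indices $i_\iota$ and orthogonal matrices $O_\iota$ such that for every $x \in K_\iota$ we have $i(x) = i_\iota$ and
\begin{align*}
O_\iota E^{cs}(x) = \{(J_xq,q) : q \in \R^{d-u}\}
\end{align*}
with a linear map $J_x : \R^{d-u} \to \R^u$ of norm at most $\tau$.
\end{lemma}

\begin{proof}
The Grassmannian is compact. So up to a null set $\interior K$ is a countable disjoint union of Borel sets on each of which one index and one orthogonal matrix will do. Keep finitely many of them and use the inner regularity of $\mu$.
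\end{proof}

All these data stay fixed until Section \ref{sec:proof}. The letter $C$ will denote constants which depend only on them and may change from line to line.

Near $K_\iota$ we use the coordinates $(p,q) := O_\iota\kappa_{i_\iota} \in \R^u\times\R^{d-u}$. Differences of points and diameters are taken in these coordinates. If $x_0 \in K_\iota$, then $\Psi_z$ is affine in them. Absorbing the isometry $O_\iota$ into $L(z)$ we can write
\begin{align*}
\Psi_z(v) = x_0 + L(z)^{-1}v .
\end{align*}

\begin{lemma} \label{lem:linear}
Let $z \in \hat M_0$ with $x_0 \in K_\iota$ and $\norm{L(z)} \leq \ell$, and put $J := J_{x_0}$. There is an invertible matrix $P$ such that the first component $a$ of $L(z)(p,q)$ satisfies
\begin{align} \label{eq:linear}
a = P(p - Jq), \qquad \tfrac12\abs{p - Jq} \leq \abs{a} \leq \ell\abs{p - Jq}.
\end{align}
\end{lemma}

\begin{proof}
The linear map $(p,q) \mapsto a$ has kernel $\{(Jq,q)\}$, so it takes the same value at $(p,q)$ and at $(p-Jq,0)$. This gives $P$ and the upper bound. The vector $(p',q') := L(z)^{-1}(a,0)$ has length at most $\abs a$ and differs from $(p,q)$ by an element of the kernel. Hence $\abs{p - Jq} = \abs{p' - Jq'} \leq 2\abs a$.
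\end{proof}

\subsection{Boxes and Admissible Graphs}

Let $r > 0$. In the coordinates near $K_\iota$ consider a rectangular grid with mesh $r$ in the $p$-directions and mesh $Hr$ in the $q$-directions. Its open cells which meet $K_\iota$ are called \emph{boxes}. The \emph{core} of a box is the concentric box scaled by the factor $1-2\beta$. If the grid is translated uniformly at random, a given point misses the cores with probability at most $2d\beta = \eta$. We fix a translate for which the part of $K_\iota$ outside the cores has measure at most $\eta\mu(K_\iota)$.

For small $r$ the closures of the boxes lie in $\interior K$ and in the domains of their charts, and all boxes are disjoint. Let $\cQ_r$ be the partition of $M$ into the boxes and the remaining set. It has at most $Cr^{-d}$ elements. The set
\begin{align*}
\Lambda_r := \Big\{ z \in \hat M_0 : \norm{L(z)} \leq \ell,\ x_0 \in \bigcup_\iota K_\iota,\ x_0 \text{ lies in the core of a box} \Big\}
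\end{align*}
satisfies
\begin{align} \label{eq:Lambda}
\hat\mu(\Lambda_r) \geq 1 - 3\eta .
\end{align}

\begin{definition}
Let $Q = I \times I'$ be a box, where $I \subset \R^u$ and $I' \subset \R^{d-u}$ are open cubes. An admissible graph in $Q$ is a set $W = \{(p,w(p)) : p \in I\}$, where $w : \bar I \to I'$ is $2\ell$-Lipschitz. We denote by $\nu_W$ the image of the normalized Lebesgue measure on $I$ under $p \mapsto (p,w(p))$. If $w$ is constant and equal to the centre of $I'$, we write $\nu_Q$ for this measure.
\end{definition}

For the element $Q$ of $\cQ_r$ which is not a box, let $\nu_Q$ be an arbitrary probability measure on $M$.

\section{Absolute Continuity at Exponentially Small Scales} \label{sec:ac}

In this section we will compare different admissible graphs in the same box. We consider times $n$ and scales $r$ with
\begin{align} \label{eq:scales}
e^{-\lambda n} \leq r \leq e^{-12\delta n},
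\end{align}
and we put $\rho := \sqrt r$. The partition
\begin{align*}
\cZ := \cQ_r \vee \cP^n \vee f^{-n}\cQ_\rho
\end{align*}
records the initial box, the itinerary and a much larger final box. Let $\cC$ be the countable partition obtained by splitting every element of $\cZ$ into the connected components of its interior and the rest. The elements of $\cC$ will be called \emph{cylinders}.

\begin{proposition} \label{prop:ac}
There is an $n_0$ with the following property. Let $n \geq n_0$, let $r$ satisfy \eqref{eq:scales} and let $z \in \Lambda_r \cap \hat f^{-n}\Lambda_\rho$. Then every admissible graph $W$ in the box $Q := \cQ_r(x_0)$ satisfies
\begin{align*}
\nu_W(\cC(x_0)) \leq (1+\eta)\, \nu_Q(\cC(x_0)).
\end{align*}
\end{proposition}

\begin{proof}
Put $Q' := \cQ_\rho(x_n)$ and $t := r^{1/4}$. Objects attached to $\hat f^jz$ carry the index $j$, for example $L_j$, $\Psi_j$ and $U_j$. The symbol $o(\cdot)$ refers to $n \to \infty$ and is uniform in $r$, $z$ and $W$. By \eqref{eq:scales} we have
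\begin{align} \label{eq:small}
nt^\alpha = o(1), \qquad e^{3\delta n}r \leq r^{3/4} = o(\rho).
\end{align}

\emph{Step 1. Iteration of the graph.} Extend the function $w$ which defines $W$ to $\R^u$ by composing it with the nearest point projection onto $\bar I$. The extension is $2\ell$-Lipschitz and takes values in $I'$. By \eqref{eq:tau} the map $p \mapsto Jw(p)$ has Lipschitz constant at most $2\ell\tau \leq 1/2$. So by Lemma \ref{lem:linear} the first component $a_0$ of
\begin{align*}
v_0 = (a_0,b_0) := L_0\big((p,w(p)) - x_0\big)
\end{align*}
is a bi-Lipschitz homeomorphism of $\R^u$ as a function of $p$, and its inverse is $4$-Lipschitz. Hence the points $v_0$ form the graph of a function $\Gamma_0$ with $\Lip\Gamma_0 \leq 4\ell(1+2\ell)$. This graph contains points of norm at most $\ell\diam Q$, so $\abs{\Gamma_0(0)} \leq Cr$.

Define $v_{j+1} = (a_{j+1},b_{j+1}) := g_j^t(v_j)$. For large $n$ Lemma \ref{lem:graph} applies at each step with $\theta \leq Ct^\alpha$. Thus $b_j = \Gamma_j(a_j)$ with
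\begin{align} \label{eq:graphs}
\Lip\Gamma_j \leq C\big(e^{-\lambda j/2} + t^\alpha\big), \qquad \abs{\Gamma_j(0)} \leq Ce^{3\delta j}r ,
\end{align}
and $\Theta_W : p \mapsto a_n$ is a bi-Lipschitz homeomorphism of $\R^u$. The number $\mathcal{J} := \abs{\det P}\prod_{j<n}\abs{\det U_j}$ does not depend on $W$. By \eqref{eq:linear}, Lemma \ref{lem:graph} iv) and \eqref{eq:small} we have almost everywhere
\begin{align} \label{eq:jacobian}
(1-o(1))(1-2\ell\tau)^u \leq \frac{\abs{\det D\Theta_W}}{\mathcal{J}} \leq (1+o(1))(1+2\ell\tau)^u .
\end{align}

\emph{Step 2. True orbits.} We claim that for large $n$
\begin{align} \label{eq:claim}
\abs{\Theta_W(p)} \leq \ell\diam Q' \quad\Longrightarrow\quad p \in I \ \text{ and } \ \norm{v_j} \leq t/2 \ \text{ for } 0 \leq j \leq n .
\end{align}
Indeed, iterating Lemma \ref{lem:graph} iii) and using \eqref{eq:graphs} and $3\delta < \lambda$ we find
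\begin{align*}
\abs{a_j} \leq Ce^{-\lambda(n-j)}\rho + Ct^\alpha e^{3\delta j}r .
\end{align*}
Together with \eqref{eq:small} and \eqref{eq:graphs} this gives $\norm{v_j} \leq C\rho \leq t/2$. Since $e^{-\lambda n} \leq r$, it also gives $\abs{a_0} = o(r)$. Write $x_0 = (p_0,q_0)$. Then \eqref{eq:linear} and \eqref{eq:tau} yield
\begin{align*}
\abs{p - p_0} \leq 2\abs{a_0} + \tau\abs{w(p) - q_0} \leq o(r) + \tau\sqrt d\,Hr < \beta r .
\end{align*}
As $x_0$ lies in the core of $Q$, we get $p \in I$, and \eqref{eq:claim} follows. Because $g_j^t = g_j$ on $\B(t)$, in this situation $f^j(p,w(p)) = \Psi_j(v_j)$ for $0 \leq j \leq n$.

\emph{Step 3. The final box.} Consider the sets
\begin{align*}
Z^* &:= \big\{ y \in Q : f^ny \in Q' \text{ and } f^jy \in \Psi_j(\B(t)) \text{ for } 0 \leq j \leq n \big\},\\
\Sigma &:= \big\{ a \in \R^u : x_n + L_n^{-1}(a,0) \in Q' \big\}.
\end{align*}
The set $\Sigma$ is convex, contains $0$ and does not depend on $W$. Since $\norm{L_n} \leq \ell$, every $a \in \Sigma$ satisfies $\abs a \leq \ell\diam Q'$. The same bound holds for $a = \Theta_W(p)$ if $(p,w(p)) \in Z^*$. For all $a$ with this bound, \eqref{eq:small} and \eqref{eq:graphs} give
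\begin{align*}
\abs{L_n^{-1}(0,\Gamma_n(a))} \leq \abs{\Gamma_n(a)} < \eps_n\beta\rho ,
\end{align*}
where $\eps_n = o(1)$ can be chosen independently of $W$. The convex set $Q' - x_n$ contains the open ball of radius $\beta\rho$ around $0$, because $x_n$ lies in the core. So adding a vector shorter than $\eps_n\beta\rho$ maps $(1-\eps_n)(Q'-x_n)$ into $Q'-x_n$, and maps $Q'-x_n$ into $(1+\eps_n)(Q'-x_n)$. With Step 2 we conclude that
\begin{align} \label{eq:sandwich}
(1-\eps_n)\Sigma \ \subset\ \Theta_W\big(\{p \in I : (p,w(p)) \in Z^*\}\big) \ \subset\ (1+\eps_n)\Sigma .
\end{align}

\emph{Step 4. The cylinder.} We show that \eqref{eq:sandwich} remains true with $\cC(x_0)$ in place of $Z^*$. The map $f$ is continuous on the sets $\Psi_j(\B(2))$. Hence $Z^*$ is open. It contains $x_0$, and it lies in $\cZ(x_0)$ by Lemma \ref{lem:charts} ii). Every point of $Z^*$ lies on a constant admissible graph. So by \eqref{eq:claim} the set $Z^*$ is the intersection of $\cZ(x_0)$ with the compact set
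\begin{align*}
\big\{ y : f^jy \in \Psi_j\big(\overline{\B(t/2)}\big) \text{ for } 0 \leq j \leq n \big\}.
\end{align*}
Thus $Z^*$ is open and closed in the interior of $\cZ(x_0)$, and $\cC(x_0)$ is the connected component of $x_0$ in $Z^*$. This settles the right-hand inclusion.

For the left-hand one let $W_\xi$, $0 \leq \xi \leq 1$, be the admissible graph of $w_\xi := (1-\xi)q_0 + \xi w$. The point $\Theta_{W_\xi}(p)$ is continuous in $(\xi,p)$, and by \eqref{eq:expansion} the inverse maps are Lipschitz uniformly in $\xi$. Hence $p = \Theta_{W_\xi}^{-1}(a)$ is continuous in $(\xi,a)$. As $(\xi,a)$ runs through $[0,1] \times (1-\eps_n)\Sigma$, the points $(p,w_\xi(p))$ form a connected set. By \eqref{eq:sandwich} it lies in $Z^*$, and for $(\xi,a) = (0,0)$ we obtain $x_0$. So it lies in $\cC(x_0)$. For $\xi = 1$ this is the left-hand inclusion.

\emph{Step 5.} Let $\abs\Sigma$ be the Lebesgue measure of $\Sigma$. We apply Step 4 and \eqref{eq:jacobian} to $W$ and to the constant graph which carries $\nu_Q$. The change of variables formula gives
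\begin{align*}
r^u\nu_W(\cC(x_0)) \leq \frac{(1+o(1))\abs\Sigma}{(1-2\ell\tau)^u\mathcal{J}}, \qquad
r^u\nu_Q(\cC(x_0)) \geq \frac{(1-o(1))\abs\Sigma}{(1+2\ell\tau)^u\mathcal{J}} .
\end{align*}
The proposition follows from the last inequality in \eqref{eq:tau}.
\end{proof}

\section{Conditional Measures Given the Past} \label{sec:conditional}

In this section we will prove the approximate Markov property. For $m \geq 1$ let
\begin{align*}
\cA_m := \cP^m \vee f^{-m}\cQ_r .
\end{align*}
Seen from time $m$, this partition records the past itinerary and the present box. For $A \in \cA_m$ let $Q(A)$ be the element of $\cQ_r$ which contains $f^mA$.

\subsection{Images of Transversal Discs}

\begin{lemma} \label{lem:discs}
There is an $r_0 > 0$ such that the following holds for $r \leq r_0$. Let $D$ be a disc and $\tilde\sigma$ a measure on $D$ with a continuous positive density. Let $z \in \hat M_0$ be such that $x_0 \in D$ and $D$ is transversal at $x_0$. Then there is an $m_0$ such that for every $m \geq m_0$ with $\hat f^mz \in \Lambda_r$:
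\begin{enumerate}
\item the connected component $V$ of $x_0$ in $D \cap \cA_m(x_0)$ is open in $D$;
\item $W := f^mV$ is an admissible graph in the box $Q := \cQ_r(x_m)$;
\item $\tilde\sigma(V \cap f^{-m}B) \leq (1+\eta)\,\tilde\sigma(V)\,\nu_W(B)$ for every Borel set $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Again the index $j$ refers to $\hat f^jz$. The tangent space of $\Psi_0^{-1}(D)$ at $0$ is the graph of a linear map from $\R^u$ to $\R^{d-u}$. Each of the maps $D_0g_j$ multiplies the slope of such a graph by at most $e^{\delta-2\lambda}$. So there are $j_0$, $t_0 > 0$ and a neighbourhood $D'$ of $x_0$ in $D$ with the following properties. We have $f^jD' \subset \Psi_j(\B(1))$ for $j \leq j_0$, and $\Psi_{j_0}^{-1}f^{j_0}$ is a $C^1$ diffeomorphism from $D'$ onto the graph of a $1$-Lipschitz function $\Gamma_{j_0}$ over $\{\abs a < t_0\}$ with $\Gamma_{j_0}(0) = 0$. Extend $\Gamma_{j_0}$ to a $1$-Lipschitz function on $\R^u$. Lemma \ref{lem:graph} with $t = 1$ then gives $1$-Lipschitz functions $\Gamma_j$, $j \geq j_0$, with $\Gamma_j(0) = 0$.

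Let $m > j_0$ and $\hat f^mz \in \Lambda_r$, and write $Q = I \times I'$. Let $(p,q)$ be the difference of two points of $x_m + L_m^{-1}(\graph\Gamma_m)$ and let $a$ be the first component of $L_m(p,q)$. By Lemma \ref{lem:charts} i) and \eqref{eq:linear}
\begin{align*}
\abs{(p,q)} \leq \norm{L_m(p,q)} = \abs a \leq \ell\abs p + \ell\tau\abs{q} .
\end{align*}
Since $\ell\tau \leq 1/4$, this gives $\abs p \leq \abs{(p,q)} \leq \abs a \leq 2\ell\abs p$. Thus on this set the coordinate $p$ is a bi-Lipschitz function of $a$, and by invariance of domain it takes all values in $\R^u$. So the set is the graph of a $2\ell$-Lipschitz function $w$ of $p$. It passes through the point $x_m$ of the core, and $2\ell\sqrt d\,r < \beta Hr$. Hence $w(\bar I) \subset I'$, and the part $W$ of the graph over $I$ is admissible.

The chart coordinates of the points of $\overline W$ have norm at most $\ell\diam Q \leq Cr$. By Lemma \ref{lem:graph} iii) their preimages $v_j = (a_j,\Gamma_j(a_j))$ satisfy
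\begin{align} \label{eq:backward}
\norm{v_j} \leq Cre^{-\lambda(m-j)}, \qquad j_0 \leq j \leq m .
\end{align}
If $r_0$ is small and $m$ is large, then $\norm{v_j} < 1$ and $\norm{v_{j_0}} < t_0$. So the $v_j$ belong to true orbits which start in $D'$. We obtain a homeomorphism $\chi$ from $\overline W$ onto a compact subset of $D'$ such that $f^m\circ\chi$ is the identity. The set $\chi(W)$ is connected and open in $D$, contains $x_0$, and lies in $\cA_m(x_0)$ by Lemma \ref{lem:charts} ii). The remaining points of $\chi(\overline W)$ are mapped by $f^m$ to the boundary of $Q$, so they do not lie in $\cA_m(x_0)$. Hence $\chi(W)$ is open and closed in $D \cap \cA_m(x_0)$ and equals $V$. This proves i) and ii).

For iii) we estimate the density of the image of $\tilde\sigma|_V$ under $f^m$ with respect to $\dx p$. By \eqref{eq:linear} the Jacobian of $p \mapsto a_m$ lies between $(1-2\ell\tau)^u\abs{\det P}$ and $(1+2\ell\tau)^u\abs{\det P}$. By \eqref{eq:backward} and Lemma \ref{lem:charts} iii) the Jacobian of $a_j \mapsto a_{j+1}$ equals $\abs{\det U_j}$ up to a factor $\exp(\pm Cr^\alpha e^{-\alpha\lambda(m-j)})$. The product of these factors lies between $\exp(-Cr^\alpha)$ and $\exp(Cr^\alpha)$. Finally $\tilde\sigma$ has a continuous positive density in the coordinate $a_{j_0}$, whose range on $V$ shrinks to $0$ as $m \to \infty$. By \eqref{eq:tau} the ratio of the essential supremum and the essential infimum of the density in question is therefore at most $1+\eta$, if $r_0$ is small and $m$ is large. This implies iii).
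\end{proof}

\subsection{The Approximate Markov Property}

\begin{proposition} \label{prop:markov}
For all sufficiently large $n$, all $r$ satisfying \eqref{eq:scales} and all $m \geq 1$ we have
\begin{align*}
\sum_{A \in \cA_m}\sum_{B \in \cC} \Big( \mu(A \cap f^{-m}B) - \mu(A)\,\nu_{Q(A)}(B) \Big)^+ \leq 11\eta .
\end{align*}
\end{proposition}

\begin{proof}
Let $n$ be so large that Proposition \ref{prop:ac} applies and $r \leq r_0$. For a finite measure $\sigma$ on $M$ let $\Delta_m(\sigma)$ be the sum above with $\sigma$ in place of $\mu$. The functional $\Delta_m$ is convex and positively homogeneous. The terms in the brackets add up to zero, and therefore $\Delta_m(\sigma) \leq \Delta_m(\tilde\sigma) + \abs{\sigma - \tilde\sigma}(M)$. Since $\mu$ is invariant and $\cA_{m+1}$ refines $f^{-1}\cA_m$, the sequence $\Delta_m(\mu)$ is non-decreasing. So it suffices to bound its limit.

Put $\Lambda := \Lambda_r \cap \hat f^{-n}\Lambda_\rho$. By \eqref{eq:Lambda} we have $\hat\mu(\Lambda) \geq 1 - 6\eta$. We lift the measures $\sigma_\omega$ of Assumption \ref{ass:discs} to measures $\hat\sigma_\omega$ on $\hat M$ by means of the conditional measures of $\hat\mu$ given $x_0$. Then $\hat\mu = \int\hat\sigma_\omega\,\dx\pi(\omega)$, so $\hat\sigma_\omega(\hat M_0) = 1$ for $\pi$-a.e.\ $\omega$. Fix such an $\omega$ and drop it from the notation. Choose a measure $\tilde\sigma$ on $D$ with a continuous positive density and $\abs{\sigma-\tilde\sigma}(M) \leq \eta$.

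Lemma \ref{lem:discs} provides a number $m_0(z)$ for $\hat\sigma$-a.e.\ $z$. To every $z$ with $m_0(z) \leq m$ and $\hat f^mz \in \Lambda$ we assign the pair $(V,B)$, where $V$ is the component from that lemma and $B := \cC(x_m)$. Lemma \ref{lem:discs} and Proposition \ref{prop:ac}, the latter applied at $\hat f^mz$, give
\begin{align} \label{eq:pair}
\tilde\sigma(V \cap f^{-m}B) \leq (1+\eta)^2\,\tilde\sigma(V)\,\nu_{Q(A)}(B),
\end{align}
where $A \in \cA_m$ is the element containing $V$. Any two of the open sets $V$ are equal or disjoint. So there are only countably many such pairs. Let $E_m$ be the union of the corresponding sets $V \cap f^{-m}B$. It contains $x_0$ for each $z$ as above. Since $m_0(z)$ is finite almost everywhere and outer measure is continuous from below,
\begin{align*}
\sigma(M \setminus E_m) \leq 1 - \hat\sigma(\hat f^{-m}\Lambda) + o(1) \qquad \text{as } m \to \infty .
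\end{align*}
For fixed $A$ and $B$ we sum \eqref{eq:pair} over the pairs $(V,B)$ with $V \subset A$ and get
\begin{align*}
\tilde\sigma(A \cap f^{-m}B \cap E_m) \leq (1+\eta)^2\,\tilde\sigma(A)\,\nu_{Q(A)}(B).
\end{align*}
Hence $\Delta_m(\tilde\sigma) \leq (2\eta+\eta^2)\tilde\sigma(M) + \tilde\sigma(M\setminus E_m) \leq 4\eta + \sigma(M \setminus E_m)$, and so
\begin{align*}
\limsup_{m\to\infty}\Big( \Delta_m(\sigma_\omega) - 1 + \hat\sigma_\omega(\hat f^{-m}\Lambda) \Big) \leq 5\eta
\end{align*}
for $\pi$-a.e.\ $\omega$. The expression in the brackets is bounded and measurable in $\omega$. By convexity and the invariance of $\hat\mu$ its integral is at least $\Delta_m(\mu) - 6\eta$. Fatou's lemma completes the proof.
\end{proof}

Since $\cC$ refines $\cP^n \vee f^{-n}\cQ_\rho$, we can rephrase this on the natural extension as follows.

\begin{corollary} \label{cor:markov}
For all sufficiently large $n$ and all $r$ satisfying \eqref{eq:scales} there is a Markov kernel $\mathbf{q}$ such that for all $m \geq 1$
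\begin{align*}
\tv\Big( \Law\big(\Pi_{-m}^{-1},\ \cQ_r(x_0),\ (\Pi_0^{n-1},\cQ_{\sqrt r}(x_n))\big),\ \Law\big(\Pi_{-m}^{-1},\cQ_r(x_0)\big)\otimes\mathbf{q} \Big) \leq 11\eta .
\end{align*}
\end{corollary}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:tv}} \label{sec:proof}

\subsection{Independence of Two Boxes}

Let $s$ and $\gamma$ be the constants of Assumption \ref{ass:mixing} for the set $K$ and put
\begin{align} \label{eq:eps}
\eps := \min\Big\{\lambda, \frac{\gamma}{4(d+s)}\Big\}.
\end{align}
Note that $\eps$ does not depend on $\delta$.

\begin{lemma} \label{lem:mixing}
Let $r := e^{-\eps k}$, $Z_0 := \cQ_r(x_0)$ and $Z_1 := \cQ_{\sqrt r}(x_k)$. For all sufficiently large $k$
\begin{align*}
\tv\big(\Law(Z_0,Z_1),\ \Law(Z_0)\times\Law(Z_1)\big) \leq 7\eta .
\end{align*}
\end{lemma}

\begin{proof}
For each box $Q$ of either scale choose a smooth function $\varphi_Q$ with $0 \leq \varphi_Q \leq \mathbf{1}_Q$ which equals $1$ on the core and satisfies $\norm{\varphi_Q}_{C^s} \leq Cr^{-s}$. For boxes $Q \in \cQ_r$ and $Q' \in \cQ_{\sqrt r}$ put
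\begin{align*}
c(Q,Q') := \int\varphi_Q\cdot\varphi_{Q'}\circ f^k\,\dx\mu, \qquad c'(Q,Q') := \int\varphi_Q\,\dx\mu\int\varphi_{Q'}\,\dx\mu .
\end{align*}
The joint law of $(Z_0,Z_1)$ dominates $c$, and the product law dominates $c'$. By \eqref{eq:Lambda} the total mass of $c$ is at least $1-6\eta$. So the distance in question is at most $6\eta + \sum\abs{c - c'}$. By Assumption \ref{ass:mixing} and \eqref{eq:eps} the last sum is at most $Cr^{-2(d+s)}e^{-\gamma k} \leq Ce^{-\gamma k/2}$.
\end{proof}

\subsection{Independence of Past and Future}

\begin{proof}[Proof of Theorem \ref{thm:tv}]
Let $\cP$, $N$ and $\eta \in (0,1/4)$ be given. We first choose $K$, then $\eps$ by \eqref{eq:eps}, then $\delta := \eps/(24N)$, and after that the charts and the remaining data of Section \ref{sec:boxes}. Let $k$ be large and let $r$, $Z_0$ and $Z_1$ be as in Lemma \ref{lem:mixing}. For $m \geq 1$ write $Y := \Pi_{-m}^{-1}$ and $F := \Pi_k^{k+Nk-1}$.

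Condition \eqref{eq:scales} holds for the time $k$ and the scale $r$, and also for the time $Nk$ and the scale $\sqrt r$. We apply Corollary \ref{cor:markov} to both pairs. In the second case we shift time by $k$ and use a past of length $m+k$. After forgetting some coordinates we obtain kernels $\mathbf{q}_0$ and $\mathbf{q}_1$ with
\begin{align}
\tv\big(\Law(Y,Z_0,Z_1),\ \Law(Y,Z_0)\otimes\mathbf{q}_0\big) &\leq 11\eta, \label{eq:first}\\
\tv\big(\Law(Y,Z_1,F),\ \Law(Y,Z_1)\otimes\mathbf{q}_1\big) &\leq 11\eta. \label{eq:second}
\end{align}
If we forget $Y$ in \eqref{eq:first} and compare with Lemma \ref{lem:mixing}, we get
\begin{align*}
\int\tv\big(\mathbf{q}_0(Z_0,\cdot),\Law(Z_1)\big)\,\dx\hat\mu \leq 18\eta .
\end{align*}
So in \eqref{eq:first} the kernel $\mathbf{q}_0$ can be replaced by $\Law(Z_1)$ at the cost of $18\eta$. Forgetting $Z_0$ we arrive at
\begin{align*}
\tv\big(\Law(Y,Z_1),\ \Law(Y)\times\Law(Z_1)\big) \leq 29\eta .
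\end{align*}
Now insert this into \eqref{eq:second} and forget $Z_1$. It follows that $\Law(Y,F)$ is within $40\eta$ of $\Law(Y)\times\nu$, where $\nu := \int\mathbf{q}_1(Z_1,\cdot)\,\dx\hat\mu$. In particular $\nu$ is within $40\eta$ of $\Law(F)$. Therefore
\begin{align*}
\tv\big(\Law(Y,F),\ \Law(Y)\times\Law(F)\big) \leq 80\eta
\end{align*}
for all large $k$, uniformly in $m$. As $\eta$ was arbitrary, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cP$ be regular and put $n := (N+1)k$. We couple the conditional law of $\Pi_0^{n-1}$ given $\Pi_{-m}^{-1}$ with its unconditional law in such a way that the last $Nk$ letters agree with maximal probability. This shows that the mean $\bar d_n$-distance is at most $1/(N+1)$ plus the total variation distance in Theorem \ref{thm:tv}. Choosing first $N$ and then $k$ large we see that $\cP$ is very weak Bernoulli. Lemma \ref{lem:regular} and Theorem \ref{thm:ornstein} now show that $(f,\mu)$ is Bernoulli. The remaining assertions hold for every non-trivial Bernoulli shift.
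\end{proof}

\begin{remark}
For given $N$ and $\eta$ only one large value of $k$ was needed. Hence Theorem \ref{thm:main} remains true if, for each $K$, the estimate \eqref{eq:mixing} holds only for an infinite set of times $n$ which does not depend on $\varphi$ and $\psi$.
\end{remark}

\section{Applications} \label{sec:applications}

In this section we will verify the assumptions in three situations. No condition on the Lyapunov exponents is imposed in any of them.

\subsection{Maps with Critical Points}

\begin{corollary}
Let $f$ be a $C^{1+\alpha}$ map of a closed manifold and let $\mu$ be an absolutely continuous invariant probability measure which is exponentially mixing for smooth functions. Then $(f,\mu)$ is Bernoulli. The same holds for an exponentially mixing SRB measure with $\log\abs{\det Df} \in \mathcal{L}^1(\mu)$.
\end{corollary}

\begin{proof}
Take finitely many charts which extend smoothly beyond the closures of their domains, and rescale them so that $\abs{D\kappa_i^{-1}} \leq 1$. Choose $i(x)$ such that $M_{i(x)}$ contains a ball of fixed radius around $x$. Then Assumption \ref{ass:integrability} holds with a constant function $R$, and Theorem \ref{thm:main} applies.
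\end{proof}

\subsection{Maps of $\R^d$ and Maps with Singularities}

\begin{corollary}
Let $\mathcal{S} \subset \R^d$ be closed, possibly empty, and let $f : \R^d \to \R^d$ be a Borel map which is $C^2$ outside $\mathcal{S}$. Put $t(x) := \min\{1,\dist(x,\mathcal{S})/2\}$. Let $\mu$ be an absolutely continuous invariant probability measure for which the functions
\begin{align*}
\log t(x), \qquad \log^+\abs{D_xf}, \qquad \log^+\sup_{y \in B(x,t(x))}\abs{D^2_yf}
\end{align*}
are integrable. If Assumption \ref{ass:mixing} holds, then $(f,\mu)$ is Bernoulli.
\end{corollary}

\begin{proof}
Use the identity as the only chart. Assumption \ref{ass:integrability} holds with $\alpha = 1$ and with $R(x)$ the maximum of $1/t(x)$, $\abs{D_xf}$ and the supremum above.
\end{proof}

For example, the integrability conditions hold if $\mu(\{\dist(\cdot,\mathcal{S}) < t\})$ is bounded by a positive power of $t$ and the first two derivatives of $f$ are bounded by a negative power of $t(x)$, up to constants. Conditions of this kind are the usual ones for billiards (see \cite{KS86}).

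\subsection{Suspensions of Actions of $\SL(n,\Z)$}

Let $n \geq 3$, $G := \SL(n,\R)$ and $G_\Z := \SL(n,\Z)$. Suppose that $G_\Z$ acts by smooth diffeomorphisms on a closed manifold $X$ and preserves an ergodic absolutely continuous probability measure. The \emph{suspension} of the action is the non-compact manifold $M := (G\times X)/G_\Z$, where $[g\zeta,y] = [g,\zeta y]$ for $\zeta \in G_\Z$. The group $G$ acts on $M$ by left multiplication. Haar measure and the measure on $X$ induce an absolutely continuous probability measure $\mu$ on $M$ which is invariant and ergodic under $G$.

\begin{theorem} \label{thm:lattice}
If $A \in G$ has an eigenvalue of modulus different from $1$, then $A$ acts on $(M,\mu)$ as a Bernoulli automorphism.
\end{theorem}

For comparison, there are ergodic measurable actions of $\SL(2,\R)$ in which the diagonal flow is not Bernoulli (see \cite{FW97}).

\begin{proof}
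We use three known facts, in which $\abs g$ is the operator norm.
\begin{enumerate}
\item There are $c, C > 0$ such that in every unitary representation of $G$ without invariant vectors the matrix coefficients of smooth vectors satisfy $\abs{\langle g\varphi,\psi\rangle} \leq C\abs g^{-c}S(\varphi)S(\psi)$, where $S$ is a Sobolev norm of fixed order (see \cite{Cowling79} and \cite[Section 3]{KSp94}).
\item There is a closed Siegel set $\mathfrak{S} \subset G$ with $\mathfrak{S}G_\Z = G$. It projects properly to $G/G_\Z$, and $\log\abs g$ is integrable over it, since the Haar density decays exponentially in the logarithmic Iwasawa coordinates (see \cite[\S1]{Borel69}).
\item The word length of $\zeta \in G_\Z$ is at most $C(1+\log\abs\zeta)$ (see \cite{LMR00}).
\end{enumerate}
The spectral radius of $A$ exceeds $1$, so $\abs{A^k}$ grows exponentially. Hence i), applied to the functions of mean zero in $\mathcal{L}^2(\mu)$, gives Assumption \ref{ass:mixing}.

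It remains to check Assumption \ref{ass:integrability}. Equip $G$ with a right-invariant metric. If $hg = g\zeta$ with $\zeta \in G_\Z \setminus\{1\}$, then $1 \leq \abs{\zeta - 1} \leq \abs g^n\abs{h-1}$. So for a small constant $c$ and $t(g) := c\abs g^{-n}$ the ball $B(g,3t(g))$ injects into $G/G_\Z$. Choose a locally finite set of points $g_j \in \mathfrak{S}$ such that the balls $B(g_j,t(g_j))$ cover $\mathfrak{S}$. On $B(g_j,2t(g_j))$ use the coordinates $\log(gg_j^{-1})$. Their products with the charts of a finite atlas of $X$, chosen as in the first application, give an atlas of $M$. By ii) this atlas is locally finite, and each chart extends beyond the compact closure of its domain. Hence there is a Riemannian metric on $M$ for which $\abs{D\kappa_i^{-1}} \leq 1$ for all $i$.

Fix a Borel fundamental domain $\mathfrak{F} \subset \mathfrak{S}$. For $x = [g,y]$ with $g \in \mathfrak{F}$ choose the chart such that $g \in B(g_j,t(g_j))$ and such that its second factor contains a ball of fixed radius around $y$. Write $Ag = g'\zeta$ with $g' \in \mathfrak{F}$ and $\zeta \in G_\Z$. Near $x$ the action of $A$ is given by
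\begin{align*}
(hg,y') \mapsto \big(AhA^{-1}g',\ \zeta y'\big).
\end{align*}
In the chosen coordinates the first component has uniformly bounded derivatives of first and second order, and it is defined on a ball of radius comparable to $\min\{t(g),t(g')\}$. The $C^2$ norm of the second component is at most exponential in the word length of $\zeta = (g')^{-1}Ag$. By iii) we can therefore take $R(x) = C(\abs g\abs{g'})^C$. The map $g \mapsto g'$ preserves Haar measure on $\mathfrak{F}$, so $\log R$ is integrable by ii). Now Theorem \ref{thm:main} applies.
\end{proof}

\end{document}
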